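\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\de}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Deg}{{\rm Deg}}
\newcommand{\Reg}{{\rm Reg}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Generic smoothness in the Signorini problem]{Almost every solution to the Signorini problem has a smooth free boundary, in all dimensions}
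\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the degenerate part of the free boundary in the Signorini problem in $\R^{n+1}$, with a $C^\infty$ obstacle. Fern\'andez-Real and Ros-Oton proved that it has dimension at most $n-2$ for almost every solution. The bound was later lowered to $n-3-\alpha_\circ$, which gives generic smoothness of the free boundary when $n+1\le 4$.

We prove that, in \emph{every} dimension, almost every solution has \emph{no} degenerate points. This holds both in the sense of prevalence and in the sense of Baire. More precisely, within explicit finite-dimensional families of boundary data, those that produce a degenerate point in a given compact set have codimension at least one, and this is optimal. Moreover, after an arbitrarily small perturbation, any monotone family of solutions has smooth free boundaries outside a set of parameters of Hausdorff dimension zero.

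The main tool is a new monotonicity formula for the difference of two arbitrary solutions.
\end{abstract}

\maketitle

\section{Introduction}

The Signorini, or thin obstacle, problem originates in the description of an elastic body resting on a rigid support \cite{Sig59}, and it also models semi-permeable membranes \cite{DL76}. Its regularity theory has been developed in \cite{AC04, ACS08, CSS08, GP09, KPS15, DS16} and in many other works; see the survey \cite{Fer22}.

Free boundaries in this problem can be very singular, but one expects the singularities to disappear under a small change of the data. This is the thin version of a conjecture of Schaeffer \cite{Sch74}, and it was known up to ambient dimension four. The purpose of this paper is to prove it in all dimensions.

\subsection{The Signorini problem}

Let $n\ge1$. We write $x=(x',y)\in\R^n\times\R$ and
\[
B_r^+=B_r\cap\{y>0\},\qquad B_r'=B_r\cap\{y=0\},\qquad S=\de B_1\cap\{y\ge0\},
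\]
and we call $\de S=\de B_1\cap\{y=0\}$ the equator. Throughout the paper we fix an obstacle $\varphi\in C^\infty(\overline{B_1'})$. The set of admissible boundary data is
\[
\cG:=\{g\in C(S): g\ge\varphi\ \text{ on }\de S\}.
\]
For $g\in\cG$, we denote by $u_g\in C(\overline{B_1^+})$ the unique solution of
\begin{equation}\label{eq.sig}
\left\{\begin{array}{rcll}
\Delta u&=&0&\text{ in }B_1^+,\\
\min\{-\de_yu,\,u-\varphi\}&=&0&\text{ on }B_1',\\
u&=&g&\text{ on }S.
\end{array}\right.
\end{equation}
It is locally $C^{1,1/2}$ in $B_1^+\cup B_1'$ (see \cite{AC04, CSS08}), and the comparison principle gives $\|u_g-u_{\tilde g}\|_{L^\infty}\le\|g-\tilde g\|_{L^\infty}$. The contact set is $\Lambda(u)=\{x\in B_1':u=\varphi\}$, and the free boundary $\Gamma(u)$ is its boundary relative to $B_1'$.

\subsection{The free boundary}

One has $\Gamma(u)=\Reg(u)\cup\Deg(u)$. A point $x_\circ\in\Gamma(u)$ is \emph{regular} if $\sup_{B_r'(x_\circ)}(u-\varphi)$ is comparable to $r^{3/2}$ as $r\downarrow0$, and it is \emph{degenerate} if this supremum is $O(r^2)$. Near a regular point, the free boundary is a $C^\infty$ manifold of dimension $n-1$; see \cite{ACS08, KPS15, DS16, JN17, KRS19}.

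Degenerate points are far from being classified. They include points of even order \cite{GP09}, of order $\frac72,\frac{11}2,\dots$, and of odd order \cite{Fer26}, as well as points whose order does not occur in the plane \cite{FS25}. There can also be points of infinite order, and then $\Deg(u)$ may have dimension arbitrarily close to $n$ \cite{FR21}.

The known generic results concern families $\{g_\lambda\}_{\lambda\in[0,1]}\subset\cG$ that are monotone, in the sense that
\begin{equation}\label{eq.mono}
g_{\mu}\ge g_\lambda\ \text{ on }S,\qquad g_{\mu}\ge g_\lambda+(\mu-\lambda)\ \text{ on }S\cap\{y\ge\tfrac12\},\qquad\text{for }\mu>\lambda.
\end{equation}
For almost every $\lambda$, the following holds.
\begin{itemize}[leftmargin=6mm]
\item $\dim_\cH\Deg(u_{g_\lambda})\le n-2$. This is the main theorem of Fern\'andez-Real and Ros-Oton \cite[Theorem 1.1]{FR21}.
\item $\Deg(u_{g_\lambda})=\varnothing$ if $n\le3$, and $\dim_\cH\Deg(u_{g_\lambda})\le n-3-\alpha_\circ$ if $n\ge4$, for some small $\alpha_\circ>0$. This is due to Fern\'andez-Real and Torres-Latorre \cite{FT23} for $\varphi=0$, and to Carducci and Colombo \cite{CC24} for general obstacles (and for all fractional Laplacians).
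\end{itemize}
As observed in \cite[Remark 1.2]{FR21}, such bounds then hold for \emph{almost every} boundary datum, in the sense of prevalence. For $n\ge4$ they leave open the possibility that some degenerate points survive all small perturbations of the data.

\subsection{Our results}

We show that this never happens. In order to give a concrete meaning to ``almost every'', fix any $\eta>0$ and consider the random function
\begin{equation}\label{eq.Psi}
\Psi(x):=\eta\,y\sum_{\alpha\in\N_0^n}\xi_\alpha\frac{(x')^\alpha}{\alpha!},
\end{equation}
where the $\xi_\alpha$ are independent and uniformly distributed in $[-1,1]$. This function is analytic, it vanishes on the equator, and $|\Psi|\le e^n\eta$ on $S$. Our main theorem is the following.

\begin{thm}\label{thm.main}
Let $n\ge1$ and $\varphi\in C^\infty(\overline{B_1'})$. Then:
\begin{enumerate}[label=(\roman*)]
\item For every $g\in\cG$ we have $\Deg(u_{g+\Psi})=\varnothing$ with probability one.
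\item For every $R<1$ there is a relatively open and dense subset of $\cG$ on which $\Deg(u_g)\cap\overline{B_R}=\varnothing$.
\end{enumerate}
In particular, for almost every boundary datum, and also for a residual set of boundary data, the whole free boundary is a (possibly empty) $C^\infty$ manifold of dimension $n-1$.
\end{thm}

For $n\ge4$ this is new even when $\varphi=0$.

\begin{rem}\label{rem.prev}
Following \cite{HSY92}, a subset of $C(S)$ is \emph{shy} if it is contained in a Borel set all of whose translates are null for one compactly supported probability measure. A property holds for \emph{almost every} datum if it fails only on a shy set. We will see that $\{g\in\cG:\Deg(u_g)\neq\varnothing\}$ is shy, the measure being the law of $\Psi$. The set $\cG$ has nonempty interior, so it is not shy.
\end{rem}

For monotone families, we can also replace ``almost every $\lambda$'' by a much stronger condition.

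\begin{thm}\label{thm.family}
Let $n\ge1$, and let $\{g_\lambda\}_{\lambda\in[0,1]}\subset\cG$ be any family satisfying \eqref{eq.mono}. Then, with probability one,
\[
\dim_\cH\big\{\lambda\in[0,1]:\Deg(u_{g_\lambda+\Psi})\neq\varnothing\big\}=0.
\]
\end{thm}

Here a single function $\Psi$, as small as we like, is added to all the data, so the new family still satisfies \eqref{eq.mono}. The proof does use this perturbation. For a prescribed family that may not be perturbed, we do not improve the bounds of \cite{FT23, CC24}.

Both theorems come from a finite-dimensional estimate. Let
\[
\cP_d:=\{y\,P(x'): P\text{ is a polynomial of degree at most }d\}\subset C(S),\qquad N:=\dim\cP_d.
\]

\begin{thm}\label{thm.codim}
Given $n\ge1$ and $R\in(0,1)$, there is $d_\circ$, depending only on $n$ and $R$, such that for every $d\ge d_\circ$ and every $g\in\cG$ the closure of
\begin{equation}\label{eq.badp}
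\big\{p\in\cP_d:\Deg(u_{g+p})\cap\overline{B_R}\ne\varnothing\big\}
\end{equation}
has Hausdorff dimension at most $N-1$.
\end{thm}

The value $N-1$ cannot be lowered; see Proposition~\ref{prop.example}.

For comparison, in the classical obstacle problem generic regularity was proved by Monneau in $\R^2$ \cite{Mon03}, by Figalli, Ros-Oton, and Serra in $\R^3$ and $\R^4$ \cite{FRS20}, and recently by Kim in $\R^5$ \cite{Kim26}. These works, like \cite{FR21, FT23, CC24}, use ordered families. They estimate by the maximum principle how fast a neighbourhood of a singular point is cleaned as the parameter moves, and conclude by a covering argument. The rate of cleaning is limited by the order to which the solution can be expanded, and this restricts the dimension.

\subsection{Ideas of the proof}

We also end with a covering argument. However, instead of one perturbation with a high rate of cleaning, we use $n+1$ perturbations with an almost linear rate. The aim is to show that having a degenerate point at a given place imposes $n+1$ conditions on the datum, while the place itself has only $n$ degrees of freedom.

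Such perturbations change sign, so the maximum principle gives no lower bound on their effect. Its role is taken by the next estimate. Let
\begin{equation}\label{eq.V0}
V_0:={\rm span}\Big\{2y-\tfrac{n+3}{3}y^3,\ x_1y,\ \dots,\ x_ny\Big\}\subset C(S).
\end{equation}

\begin{prop}\label{prop.intro}
Let $g,\tilde g\in\cG$ be such that $g-\tilde g\in V_0$. Then
\[
\sup_{B_r^+}|u_g-u_{\tilde g}|\ge c\,r^2\,\|g-\tilde g\|_{L^\infty(S)}\qquad\text{for all }r\in(0,1),
\]
where $c>0$ depends only on $n$.
\end{prop}

Nothing is assumed here about the two contact sets. A heuristic reason is the following. Impose a Dirichlet condition on any part of the equator, and a Neumann condition on the rest. By comparison with the two extreme cases, the first $n+1$ eigenfunctions on $S$ have homogeneity at most $2$, and all the others have homogeneity at least $2$. We construct an indefinite quadratic quantity, monotone in the radius, which keeps these two groups apart however the contact sets change from one scale to the next.

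By a theorem of Franceschini and Savin \cite{FS24}, a degenerate point has order either $2$ or at least $3$. Two solutions with points of order at least $3$ in $B_r$ differ by $O(r^3)$ there. If their data differ by an element of $V_0$, Proposition~\ref{prop.intro} shows that this element has size $O(r)$. Near points of order $2$ the difference is only $O(r^2)$. On the other hand, it is almost harmonic, and this improves the lower bound from $r^2$ to $r^{1+\eps}$.

Several ingredients have predecessors. The monotone quantity is an energy of Weiss type (cf.\ \cite{GP09}), corrected by moments against harmonic polynomials that vanish on $\{y=0\}$; such moments appear in \cite[Appendix B]{FRS20}. Domain monotonicity of eigenvalues is used in \cite{CC24} to obtain frequency gaps. The small capacity of the contact set at points of order $2$ is exploited in \cite{FR21, FJ21}. Invariant quadratic cones are classical in the theory of inertial manifolds \cite{MS88}, and growth rates of Jacobi fields are used in \cite{LW22} to perturb away isolated singularities of minimal hypersurfaces.

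\subsection{Organization of the paper}

Section~\ref{sec.mono} contains the monotonicity formula and the proof of Proposition~\ref{prop.intro}. In Section~\ref{sec.pert} we compare the data of two solutions that have nearby degenerate points, and in Section~\ref{sec.dim} we turn this comparison into a dimension bound. Theorems~\ref{thm.main}, \ref{thm.family}, and \ref{thm.codim} are proved in Section~\ref{sec.main}. Section~\ref{sec.example} shows that Theorem~\ref{thm.codim} is sharp.

\section{A monotonicity formula for differences of solutions}\label{sec.mono}

In this section, constants depend only on $n$ unless we say otherwise. We work in the class
\[
\cD:=\big\{w\in C^1(B_1^+\cup B_1'):\ \Delta w=0\text{ in }B_1^+,\quad w\,\de_yw\ge0\text{ on }B_1'\big\}.
\]
It contains the difference of any two solutions $u,\tilde u$ with the same obstacle, because on $B_1'$
\[
(u-\tilde u)\,\de_y(u-\tilde u)=-(u-\varphi)\de_y\tilde u-(\tilde u-\varphi)\de_yu\ge0 .
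\]
We extend the functions of $\cD$ evenly in $y$, and we write
\[
[w]_r:=\Big(\frac1{|B_r|}\int_{B_r}w^2\Big)^{1/2}.
\]
For $w\in\cD$, the distribution $\Delta w$ is the measure with density $2\de_yw$ on $B_1'$. Hence $w$ is subharmonic where it is positive and superharmonic where it is negative, so that \emph{$|w|$ is subharmonic in $B_1$}. Also $\Delta(w^2)\ge2|\nabla w|^2$, that is,
\begin{equation}\label{eq.cacc}
\int|\nabla w|^2\zeta\le\frac12\int w^2\Delta\zeta\qquad\text{for all }0\le\zeta\in C_c^\infty(B_1).
\end{equation}
Equality holds if $w$ is harmonic in $B_1$.

For functions on the half-sphere we set
\[
\la f,h\ra:=\frac1{\cH^n(S)}\int_Sfh\,d\cH^n,\qquad \la f,h\ra_\de:=\frac1{\cH^n(S)}\int_{\de S}fh\,d\cH^{n-1},\qquad\|f\|^2:=\la f,f\ra,
\]
and
\[
E(f,h):=\la\nabla_Sf,\nabla_Sh\ra-2(n+1)\la f,h\ra,\qquad E(f):=E(f,f),\qquad m:=n+3.
\]
If $q$ is a homogeneous harmonic polynomial of degree $k$ and $f\in H^1(S)$, integration by parts gives
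\begin{equation}\label{eq.green}
E(f,q)=\omega_k\la f,q\ra-\la f,\de_yq\ra_\de,\qquad\omega_k:=(k-2)(k+n+1).
\end{equation}
Note that $\omega_1=-(m-1)$, $\omega_2=0$, and $\omega_3=m+1$. The polynomials $q$ that are even in $y$ provide an orthogonal basis of eigenfunctions of $E$ on $H^1(S)$. Those that are odd in $y$ provide one on $H_0^1(S)$, the subspace of functions vanishing on the equator. In both cases the eigenvalue is $\omega_k$.

We will use the odd spherical harmonics
\[
q_1:=y,\qquad \psi_i:=x_iy\quad(1\le i\le n),\qquad q_3:=y|x|^2-\tfrac m3y^3.
\]
They are mutually orthogonal, and on the equator $\de_yq_1=\de_yq_3=1$ and $\de_y\psi_i=x_i$. The averages over $S$ of $y^2$, $y^4$, and $y^6$ are $\frac1{n+1}$, $\frac3{(n+1)(n+3)}$, and $\frac{15}{(n+1)(n+3)(n+5)}$. Therefore
\begin{equation}\label{eq.norms}
\|q_1\|^2=\frac1{n+1},\qquad\|\psi_i\|^2=\frac1{(n+1)m},\qquad\|q_3\|^2=\frac{2n}{3(n+1)(n+5)}.
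\end{equation}
If we put $\psi_0:=q_1+q_3$, then $\psi_0,\dots,\psi_n$ is an orthogonal basis of the space $V_0$ in \eqref{eq.V0}.

We begin with an inequality on the half-sphere.

\begin{lem}\label{lem.static}
For $f\in H^1(S)$, $k\in\{1,3\}$, and $1\le i\le n$, let
\begin{equation}\label{eq.moments}
b_k=\la f,q_k\ra,\qquad a_i=\la f,\psi_i\ra,\qquad\gamma_0=\la f,1\ra_\de,\qquad\gamma_i=\la f,x_i\ra_\de.
\end{equation}
Then
\[
E(f)\ge\sum_{k=1,3}\frac{(\omega_kb_k-\gamma_0)^2}{\omega_k\|q_k\|^2}+(n+1)m\sum_{i=1}^n\Big(\frac{2\gamma_i^2}{m^2-1}-2a_i\gamma_i\Big).
\]
\end{lem}

\begin{proof}
Expanding in spherical harmonics of $x'/|x'|$, we write $f=f_0+\sum_{i=1}^nf_i+f_*$. Here $f_0$ depends only on $y$, $f_i$ is $x_i$ times a function of $y$, and $f_*$ collects the harmonics of degree at least two (so $f_*=0$ if $n=1$). This decomposition is orthogonal for $\la\cdot,\cdot\ra$, $\la\cdot,\cdot\ra_\de$, and $E$. The numbers $b_k,\gamma_0$ depend only on $f_0$, and $a_i,\gamma_i$ depend only on $f_i$. Since $f_*$ is orthogonal to $1,x_1,\dots,x_n$, we have $E(f_*)\ge0$.

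\smallskip\noindent{\bf Step 1: the term $f_0$.}
The harmonic polynomial $p_2=|x'|^2-ny^2$ equals $1$ on the equator, and $E(\cdot,p_2)=0$ by \eqref{eq.green}. Choose $s\in\R$ such that $\tilde f=f_0-sp_2\in H_0^1(S)$. Then $E(f_0)=E(\tilde f)$ and
\[
\omega_k\la\tilde f,q_k\ra=E(\tilde f,q_k)=E(f_0,q_k)=\omega_kb_k-\gamma_0\qquad(k=1,3).
\]
The only negative eigenvalue of $E$ on $H^1_0(S)$ is that of $q_1$. Hence
\[
E(f_0)\ge\sum_{k=1,3}\omega_k\frac{\la\tilde f,q_k\ra^2}{\|q_k\|^2}=\sum_{k=1,3}\frac{(\omega_kb_k-\gamma_0)^2}{\omega_k\|q_k\|^2}.
\]

\smallskip\noindent{\bf Step 2: the terms $f_i$.}
Write $f_i=a_i\|\psi_i\|^{-2}\psi_i+h$, so that $\la h,\psi_i\ra=0$. By \eqref{eq.green} we have $E(\psi_i)=0$ and $E(h,\psi_i)=-\gamma_i$. Thus
\begin{equation}\label{eq.fi}
E(f_i)=E(h)-2a_i\gamma_i\|\psi_i\|^{-2}.
\end{equation}
The even harmonic polynomials $p_1=x_i$ and $p_3=x_i(|x'|^2-(n+2)y^2)$ both equal $x_i$ on the equator. Fix $k\in\{1,3\}$ and let $E_k:=E-\omega_k\la\cdot,\cdot\ra$, so that $E_k(\cdot,p_k)=0$. Choose $s$ such that $\tilde h=h-sp_k\in H_0^1(S)$. Then
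\[
-\omega_k\la\tilde h,\psi_i\ra=E_k(\tilde h,\psi_i)=E_k(h,\psi_i)=-\gamma_i.
\]
The function $\tilde h$ is orthogonal to $q_1$ and to $\psi_j$ for $1\le j\le n$, $j\ne i$. Apart from $\psi_i$, its expansion in odd harmonics therefore involves only degrees $l\ge3$, for which $\omega_l\ge\omega_k$. It follows that
\[
E_k(h)=E_k(\tilde h)\ge-\omega_k\frac{\la\tilde h,\psi_i\ra^2}{\|\psi_i\|^2}=-\frac{\gamma_i^2}{\omega_k\|\psi_i\|^2}.
\]
Since $2mE=(m+1)E_1+(m-1)E_3$, we obtain
\[
E(h)\ge\frac1{2m}\Big(\frac{m+1}{m-1}-\frac{m-1}{m+1}\Big)\frac{\gamma_i^2}{\|\psi_i\|^2}=\frac{2}{m^2-1}\,\frac{\gamma_i^2}{\|\psi_i\|^2}.
\]
We conclude by \eqref{eq.fi} and \eqref{eq.norms}, adding up all the terms.
\end{proof}

We can now introduce the monotone quantity.

\begin{defi}\label{defi.W}
Let $w\in C^1(B_1^+\cup B_1')$, and let $v(t,\theta):=e^{-2t}w(e^t\theta)$ for $t<0$ and $\theta\in S$. Let $b_k(t),a_i(t),\gamma_0(t),\gamma_i(t)$ be the moments \eqref{eq.moments} of $v(t,\cdot)$. Denoting derivatives in $t$ by dots, we put
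\[
\sigma_1:=\dot b_1+(m-1)b_1,\qquad\sigma_3:=\dot b_3+(m+1)b_3,\qquad\tau_i:=\dot a_i+ma_i,
\]
and, for $r=e^t$,
\[
W(r,w):=\la v,\dot v\ra+\frac m2\|v\|^2-\frac34(\sigma_1+\sigma_3)^2-(n+1)\sum_{i=1}^n\tau_i^2.
\]
\end{defi}

The quantity $W$ is a quadratic form in $w$, and $W(r,w(\rho\,\cdot))=\rho^4W(\rho r,w)$. Moreover $|W|\le C(\|v\|^2+\|\dot v\|^2)$. Hence, for $0<r_1<r_2<1$,
\begin{equation}\label{eq.bounded}
w\mapsto\int_{r_1}^{r_2}W(r,w)\,dr\quad\text{is a quadratic form bounded in the norm of }H^1(B_{r_2}^+).
\end{equation}

\begin{thm}\label{thm.mono}
There is $c>0$ such that, for every $w\in\cD$,
\[
\frac d{dt}W(e^t,w)\ge c\,\|\dot v(t,\cdot)\|^2\qquad\text{for all }t<0.
\]
In particular $W(\cdot,w)$ is nondecreasing, and it is constant only if $w$ is $2$-homogeneous.
\end{thm}

\begin{proof}
The function $v$ is $C^1$ up to the equator, where $v\,\de_yv\ge0$. In $\{y>0\}$ it solves
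\[
\ddot v+m\dot v+\Delta_Sv+2(n+1)v=0.
\]
We multiply this equation by $v$, $q_k$, or $\psi_i$, integrate by parts on $(t_1,t_2)\times(S\cap\{y>s\})$, and let $s\downarrow0$. Using \eqref{eq.green}, we get
\begin{gather}
\frac d{dt}\Big(\la v,\dot v\ra+\frac m2\|v\|^2\Big)=\|\dot v\|^2+E(v)+\la v,\de_yv\ra_\de\ge\|\dot v\|^2+E(v),\label{eq.energy}\\
\ddot b_k+m\dot b_k=e_k:=\omega_kb_k-\gamma_0,\qquad\ddot a_i+m\dot a_i=-\gamma_i.\label{eq.odes}
\end{gather}
The right-hand sides are continuous in $t$, so these identities hold classically. From \eqref{eq.odes},
\begin{equation}\label{eq.sigma}
\dot\sigma_1=e_1-\dot b_1=-\sigma_1-\gamma_0,\qquad\dot\sigma_3=e_3+\dot b_3=\sigma_3-\gamma_0,\qquad\dot\tau_i=-\gamma_i.
\end{equation}
In particular $\sigma_1+\sigma_3=\dot\sigma_3-\dot\sigma_1$, and thus
\[
\frac12\frac d{dt}(\sigma_1+\sigma_3)^2=(e_3+\dot b_3)^2-(e_1-\dot b_1)^2,\qquad\frac12\frac d{dt}\tau_i^2=-(\dot a_i+ma_i)\gamma_i.
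\]

Let $Z$ be the component of $\dot v$ orthogonal to $q_1,q_3,\psi_1,\dots,\psi_n$. We combine the last two identities with \eqref{eq.energy} and Lemma~\ref{lem.static}. The terms $a_i\gamma_i$ cancel, and by \eqref{eq.norms} we are left with
\[
\frac d{dt}W\ge\|Z\|^2+I_1+I_3+(n+1)\sum_{i=1}^nJ_i,
\]
where
\begin{align*}
I_1&=(n+1)\Big(\dot b_1^2-\frac{e_1^2}{n+2}\Big)+\frac32(e_1-\dot b_1)^2,\\
I_3&=\frac{3(n+1)(n+5)}{2n}\Big(\dot b_3^2+\frac{e_3^2}{n+4}\Big)-\frac32(e_3+\dot b_3)^2,\\
J_i&=m\dot a_i^2+2\dot a_i\gamma_i+\frac{2m}{m^2-1}\gamma_i^2.
\end{align*}
Each of these is a positive definite form in its two variables. Indeed, $I_1$ has positive diagonal entries and determinant
\[
\Big(n+\frac52\Big)\frac{n+4}{2(n+2)}-\frac94>\frac{n+4}2-\frac94>0.
\]
For $I_3$ it suffices to use $(e_3+\dot b_3)^2\le(n+5)\big(\dot b_3^2+\frac{e_3^2}{n+4}\big)$ and $\frac{n+1}n>1$. Finally, $J_i$ has determinant $\frac{2m^2}{m^2-1}-1>0$. Hence $\frac d{dt}W\ge c\big(\|Z\|^2+\dot b_1^2+\dot b_3^2+\sum_i\dot a_i^2\big)$, which gives the result.
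\end{proof}

A negative value of $W$ forces both a lower bound and a doubling property.

\begin{cor}\label{cor.doubling}
Let $w\in\cD$. Then:
\begin{enumerate}[label=(\roman*)]
\item $-W(r,w)\le Cr^{-4}[w]_r^2$ for all $r\in(0,1)$.
\item If $W(\cdot,w)\le0$ in $(0,1)$, then $[w]_1\le C[w]_{1/2}$.
\end{enumerate}
\end{cor}

\begin{proof}
By monotonicity, $-W(r,w)$ is at most the average of $-W(\cdot,w)$ over $(r/4,r/2)$. Thus (i) follows from \eqref{eq.bounded}, \eqref{eq.cacc}, and scaling.

In case (ii), Theorem~\ref{thm.mono} and (i) give
\[
c\int_{-\log4}^0\|\dot v\|^2\,dt\le-W(\tfrac14,w)\le C[w]_{1/2}^2.
\]
We also have $\|v(t,\cdot)\|\le C[w]_{1/2}$ for some $t\in(-\log4,-\log2)$. The same bound, with a larger constant, therefore holds for all $t\in(-\log4,0)$, and we integrate it in $t$.
\end{proof}

The quantity $W$ involves the radial derivative of $w$, which cannot be prescribed on $S$. Even so, for boundary values in $V_0$ its sign is determined.

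\begin{lem}\label{lem.bdry}
Let $w\in\cD\cap C(\overline{B_1^+})$ with $\psi:=w|_S\in V_0$. Then $W(r,w)\le-c\|\psi\|^2$ for all $r\in(0,1)$.
\end{lem}

\begin{proof}
Write $v=\sum_{i=0}^n\beta_i(t)\psi_i+v^\perp$, with $v^\perp$ orthogonal to $V_0$. Then
\[
\la v,\dot v\ra=\frac12\frac d{dt}\|v^\perp\|^2+\beta_0(\dot b_1+\dot b_3)+\sum_{i=1}^n\beta_i\dot a_i.
\]
The function $\|v^\perp\|^2$ is nonnegative and tends to $0$ as $t\uparrow0$. Hence its derivative is nonpositive along some sequence $t_j\uparrow0$. With $\sigma=\sigma_1+\sigma_3$ we have
\[
\dot b_1+\dot b_3=\sigma-(m-1)b_1-(m+1)b_3,\qquad\dot a_i=\tau_i-\frac{\beta_i}{n+1}.
\]
Since $\beta_0\sigma-\frac34\sigma^2\le\frac13\beta_0^2$ and $\beta_i\tau_i-(n+1)\tau_i^2\le\frac{\beta_i^2}{4(n+1)}$, at $t=t_j$ we find
\[
W\le\frac m2\|v\|^2+\frac{\beta_0^2}3-\beta_0\big((m-1)b_1+(m+1)b_3\big)-\frac3{4(n+1)}\sum_{i=1}^n\beta_i^2.
\]
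No derivatives appear on the right, so we can let $j\to\infty$. If $\psi=\sum_{i=0}^n\bar\beta_i\psi_i$, then $\beta_i\to\bar\beta_i$ and $b_k\to\bar\beta_0\|q_k\|^2$. The right-hand side thus tends to
\[
\bar\beta_0^2\Big(\frac13-\frac{m-2}2\|q_1\|^2-\frac{m+2}2\|q_3\|^2\Big)-\sum_{i=1}^n\frac{\bar\beta_i^2}{4(n+1)}\le-\frac{\bar\beta_0^2}6-\sum_{i=1}^n\frac{\bar\beta_i^2}{4(n+1)},
\]
where we used $(m-2)\|q_1\|^2=1$. The lemma follows from the monotonicity of $W$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.intro}]
Apply Lemma~\ref{lem.bdry} and Corollary~\ref{cor.doubling}(i) to $w=u_g-u_{\tilde g}$, and recall that all norms on $V_0$ are equivalent.
\end{proof}

To end the section, we improve the exponent $2$ for functions that are harmonic across most of $B_1'$.

\begin{lem}\label{lem.flat}
For every $\eps\in(0,1)$ there are $\vartheta,\delta_1\in(0,\frac12)$, depending only on $n$ and $\eps$, with the following property. Let $w\in\cD$ satisfy $W(\cdot,w)\le0$ in $(0,1)$. Assume that, for some unit vectors $\nu,\tilde\nu\in\R^n$,
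\[
\de_yw=0\quad\text{on}\quad B_1'\cap\{|x'\cdot\nu|>\delta_1\}\cap\{|x'\cdot\tilde\nu|>\delta_1\}.
\]
Then $[w]_\vartheta\ge\vartheta^{1+\eps}[w]_1$.
\end{lem}

\begin{proof}
{\bf Step 1.} We claim that every function $h$ that is harmonic in $B_1$, even in $y$, and such that $W(\cdot,h)\le0$, satisfies
\begin{equation}\label{eq.affine}
|h(0)|+|\nabla h(0)|\ge c\,[h]_{1/2}.
\end{equation}
If not, there are such functions $h_j$ with $[h_j]_{1/2}=1$ and $|h_j(0)|+|\nabla h_j(0)|\to0$. By Corollary~\ref{cor.doubling}(ii) they are bounded in $L^2(B_1)$. A subsequence then converges in $C^1_{\rm loc}(B_1)$ to an even harmonic function $h\not\equiv0$ with $h(0)=0$, $\nabla h(0)=0$, and $W(\cdot,h)\le0$.

Let $h_2$ be the quadratic Taylor polynomial of $h$ at the origin. For $h_2$, all the quantities in Definition~\ref{defi.W} are independent of $t$. Hence $\sigma_1+\sigma_3=0$ by \eqref{eq.sigma}. Also $\tau_i=0$, because $h_2$ is even in $x'$. Therefore $W(0^+,h)=\frac m2\|h_2\|^2\ge0$. By monotonicity, $W(\cdot,h)\equiv0$ and $h_2=0$. But then $h$ is $2$-homogeneous by Theorem~\ref{thm.mono}, so $h=h_2=0$. This contradiction proves \eqref{eq.affine}.

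By the orthogonality of spherical harmonics, \eqref{eq.affine} implies
\begin{equation}\label{eq.linear}
[h]_\vartheta\ge c_1\vartheta\,[h]_{1/2}\qquad\text{for all }\vartheta\in(0,\tfrac12).
\end{equation}

\smallskip\noindent{\bf Step 2.} Let $C_1$ be the constant in Corollary~\ref{cor.doubling}(ii), and fix $\vartheta\in(0,\frac12)$ with $\vartheta^\eps<c_1/C_1$. Suppose that no $\delta_1$ works. Then there are functions $w_j$ that satisfy the hypotheses with $\delta_1=1/j$, and such that $[w_j]_1=1$ and $[w_j]_\vartheta<\vartheta^{1+\eps}$.

By the subharmonicity of $|w_j|$ and \eqref{eq.cacc}, the sequence is locally bounded in $L^\infty$ and in $H^1$. Along a subsequence, $w_j\to h$ weakly in $H^1_{\rm loc}(B_1)$ and strongly in $L^2_{\rm loc}(B_1)$, and the vectors $\nu_j,\tilde\nu_j$ converge. The limit $h$ is even and locally bounded, and it is harmonic outside two subspaces of codimension two in $\R^{n+1}$. These have zero capacity, so $h$ is harmonic in $B_1$. Now \eqref{eq.cacc} gives
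\[
\limsup_{j\to\infty}\int|\nabla w_j|^2\zeta\le\frac12\int h^2\Delta\zeta=\int|\nabla h|^2\zeta\qquad\text{for all }0\le\zeta\in C_c^\infty(B_1),
\]
so the convergence is strong in $H^1_{\rm loc}(B_1)$. By \eqref{eq.bounded}, applied on every interval, $W(\cdot,h)\le0$. Since $[h]_{1/2}\ge1/C_1$, we deduce from \eqref{eq.linear} that $\vartheta^{1+\eps}\ge[h]_\vartheta\ge c_1\vartheta/C_1$. This contradicts the choice of $\vartheta$.
\end{proof}

\section{Behaviour of degenerate points under perturbations}\label{sec.pert}

From now on we fix $R\in(0,1)$, and we define the set of \emph{bad data}
\[
\cB_R:=\text{the closure in $C(S)$ of }\ \{g\in\cG:\Deg(u_g)\cap\overline{B_R}\neq\varnothing\}.
\]
It is contained in $\cG$. We extend the obstacle by
\[
\Phi(x',y):=\varphi(x')-\tfrac12y^2\Delta\varphi(x').
\]

Let us list the known results that we need. The generalized frequency formula assigns to each $x_\circ\in\Gamma(u)$ an order $\kappa\in\{\frac32\}\cup[2,\infty]$, and $x_\circ$ is degenerate exactly when $\kappa\ge2$. The following properties are proved in \cite{CSS08, GP09, GR19}; see also \cite[Section 2]{FR21}.
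\begin{enumerate}[label=(K\arabic*)]
\item If $k\in\{2,3\}$, $\kappa\ge k$, and $|x_\circ|\le R$, then $|u-\Phi|\le C|x-x_\circ|^k$ in $B_\rho^+(x_\circ)$. The constants $C$ and $\rho>0$ depend only on $n$, $R$, $\varphi$, and a bound for $\|u\|_{L^\infty}$.
\item If $\kappa=2$, then $(u-\varphi)(x_\circ+(x',0))=Q(x')+o(|x'|^2)$ for some quadratic form $Q\ge0$, $Q\not\equiv0$.
\item If $\kappa<\infty$, then the blow-ups at $x_\circ$ are nonzero $\kappa$-homogeneous global solutions with zero obstacle.
\end{enumerate}
In those references (K1) is written for $u-\varphi+T-T^{\rm ext}$, where $T(x')$ is a Taylor polynomial of $\varphi$ at $x_\circ$ and $T^{\rm ext}$ is its even harmonic extension. If $T$ has order at least three, this function differs from $u-\Phi$ by $O(|x-x_\circ|^4)$. We also use the theorem of Franceschini and Savin \cite[Theorem 1]{FS24} (see also \cite[Theorem 2]{FS25}):
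\begin{enumerate}[label=(K\arabic*),start=4]
\item In any dimension, there is no nonzero $\kappa$-homogeneous global solution with zero obstacle and $\kappa\in(2,3)$.
\end{enumerate}

\begin{defi}
Let $u$ be a solution, $x_\circ\in\overline{B_R'}$, $\delta\in(0,1)$, and let $j>\frac1{1-R}$ be an integer. We say that $x_\circ$ is \emph{$j$-cubic} if
\[
|u-\Phi|\le j|x-x_\circ|^3\quad\text{in }B^+_{1/j}(x_\circ).
\]
We say that $x_\circ$ is \emph{$(j,\delta)$-flat} if $|u-\Phi|\le j|x-x_\circ|^2$ in $B^+_{1/j}(x_\circ)$ and, for some unit vector $\nu\in\R^n\times\{0\}$,
\[
\Lambda(u)\cap B_{1/j}(x_\circ)\subset\big\{x:|(x-x_\circ)\cdot\nu|\le\delta|x-x_\circ|\big\}.
\]
\end{defi}

\begin{lem}\label{lem.types}
Let $g\in\cB_R$ and $\delta\in(0,1)$. Then, for some $j$, the solution $u_g$ has a $j$-cubic point or a $(j,\delta)$-flat point in $\overline{B_R'}$.
\end{lem}

\begin{proof}
Let $u=u_g$. Take $g_l\to g$ and $x_l\in\Deg(u_{g_l})\cap\overline{B_R}$ with $x_l\to x_\circ$. We have $u_{g_l}\to u$ uniformly, and the constants in (K1) are uniform in $l$. Hence $u-\Phi=O(|x-x_\circ|^2)$. In particular $x_\circ\in\Lambda(u)$, and $x_\circ$ is not a regular point.

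Suppose first that $x_\circ\in\Gamma(u)$. By (K3) and (K4), its order is either $2$ or at least $3$. In the second case $x_\circ$ is $j$-cubic for large $j$, by (K1). In the first case, the form in (K2) satisfies $Q(x')\ge c(x'\cdot\nu)^2$ for some $c>0$ and some unit vector $\nu$. Contact points $x$ then satisfy $|(x-x_\circ)\cdot\nu|=o(|x-x_\circ|)$, so $x_\circ$ is $(j,\delta)$-flat for large $j$.

Suppose now that $x_\circ$ lies in the interior of $\Lambda(u)$. Near $x_\circ$, the function $U=u-\Phi$ is smooth up to $\{y=0\}$, where it satisfies $U=0$, $\de_{yy}U=0$, and $\de_yU\le0$. Since $\de_yU(x_\circ)=0$, the tangential gradient of $\de_yU$ also vanishes at $x_\circ$. Thus $U$ vanishes at $x_\circ$ together with its first and second derivatives, and $x_\circ$ is $j$-cubic for large $j$.
\end{proof}

In order to use Section~\ref{sec.mono} around a point $z\in\overline{B_R'}$, we move that point to the origin by a conformal map. Let
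\[
D_z(x):=1+2x\cdot z+|x|^2|z|^2,\qquad T_z(x):=z+(1-|z|^2)\frac{x+|x|^2z}{D_z(x)}.
\]
Then $D_z\ge(1-R)^2$ in $\overline{B_1}$, and $T_z$ is a M\"obius transformation with conformal factor $(1-|z|^2)/D_z$. It maps each of the sets $B_1^+$, $B_1'$, and $S$ onto itself, and
\begin{equation}\label{eq.Tz}
|T_z(x)-z-(1-|z|^2)x|\le C|x|^2\qquad\text{in }B_1,
\end{equation}
with $C=C(R)$. The Kelvin transform
\[
K_zw:=D_z^{-\frac{n-1}2}\,w\circ T_z
\]
preserves harmonic functions. Since $D_z$ is even in $y$ and $T_z$ commutes with the reflection in $y$, on $B_1'$ the derivative $\de_y(K_zw)$ is a positive multiple of $(\de_yw)\circ T_z$. Hence $K_z$ maps $\cD$ into $\cD$. It also acts on $L^1(S)$, where $K_z$ and $K_z^{-1}$ have norms bounded in terms of $n$ and $R$. We define
\[
V_z:=K_z^{-1}V_0 .
\]
This is an $(n+1)$-dimensional space of smooth functions on $S$ that vanish on the equator. In what follows, $\dist$ denotes the distance in $L^1(S)$.

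The conclusion of Lemma~\ref{lem.bdry} persists in a cone around $V_z$.

\begin{lem}\label{lem.cone}
There are $\delta_\circ,c_\circ\in(0,\frac12)$, depending only on $n$ and $R$, such that the following holds. Let $z\in\overline{B_R'}$, $g,\tilde g\in\cG$, and $\ell:=\|g-\tilde g\|_{L^1(S)}$. If $\dist(g-\tilde g,V_z)\le\delta_\circ\ell$, then $w:=K_z(u_g-u_{\tilde g})$ satisfies
\[
W(\rho,w)\le0\qquad\text{and}\qquad[w]_\rho\ge c_\circ\rho^2\ell\qquad\text{for all }\rho\in(0,\tfrac14].
\]
\end{lem}

\begin{proof}
Take $\psi\in V_z$ with $\|g-\tilde g-\psi\|_{L^1}\le\delta_\circ\ell$, so that $\ell/2\le\|\psi\|_{L^1}\le2\ell$. Since $\tilde g+\psi\in\cG$, we can write $w=w_1+w_2$ with
\[
w_1:=K_z(u_{\tilde g+\psi}-u_{\tilde g}),\qquad w_2:=K_z(u_g-u_{\tilde g+\psi}).
\]
The three functions $w,w_1,w_2$ belong to $\cD\cap C(\overline{B_1^+})$. By subharmonicity, $\sup_{B_{3/4}}|w_i|\le C\|w_i\|_{L^1(S)}$. Together with \eqref{eq.cacc}, this gives
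\[
\|w_1\|_{H^1(B_{1/2})}\le C\ell,\qquad\|w_2\|_{H^1(B_{1/2})}\le C\delta_\circ\ell.
\]
On the other hand, $w_1|_S=K_z\psi\in V_0$, so $W(\cdot,w_1)\le-c\ell^2$ by Lemma~\ref{lem.bdry}. Using Theorem~\ref{thm.mono} and \eqref{eq.bounded}, for $\rho\le\frac14$ we get
\[
W(\rho,w)\le4\int_{1/4}^{1/2}W(r,w_1+w_2)\,dr\le-c\ell^2+C\delta_\circ\ell^2\le-\frac c2\ell^2,
\]
provided $\delta_\circ$ is small. The lower bound for $[w]_\rho$ follows from Corollary~\ref{cor.doubling}(i).
\end{proof}

The next proposition makes precise the idea that a degenerate point imposes $n+1$ conditions on the datum. It is important that $\delta_\circ$ depends neither on $\eps$ nor on $j$.

\begin{prop}\label{prop.sep}
Let $\eps\in(0,1)$, let $\delta:=\delta_1/2$ with $\delta_1$ as in Lemma~\ref{lem.flat}, and let $j>\frac1{1-R}$. There are $M$ and $r_\circ>0$, depending only on $n$, $R$, $\eps$, and $j$, such that the following holds.

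Let $z\in\overline{B_R'}$, $r\in(0,r_\circ)$, and $g,\tilde g\in\cG$. Assume that $u_g$ and $u_{\tilde g}$ both have a $j$-cubic point in $B_r(z)$, or that they both have a $(j,\delta)$-flat point in $B_r(z)$. Then
\begin{equation}\label{eq.sep}
\|g-\tilde g\|_{L^1(S)}\le\delta_\circ^{-1}\,\dist(g-\tilde g,V_z)+Mr^{1-\eps}.
\end{equation}
\end{prop}

\begin{proof}
In this proof, constants depend on $n$, $R$, $\eps$, and $j$. Let $\ell$ and $w$ be as in Lemma~\ref{lem.cone}. If $\dist(g-\tilde g,V_z)>\delta_\circ\ell$ there is nothing to prove, so we may assume that the lemma applies. By \eqref{eq.Tz} we have $T_z(B_\rho)\subset B_{C\rho}(z)$.

\smallskip\noindent{\bf Cubic points.} For small $r$, both solutions differ from $\Phi$ by at most $Cr^3$ in $T_z(B_r^+)$. Hence $c_\circ r^2\ell\le[w]_r\le Cr^3$, and $\ell\le Cr$.

\smallskip\noindent{\bf Flat points.} Let $x_\circ\in B_r(z)$ be the flat point of $u_g$, let $\nu$ be the associated vector, and set $\mu=1-|z|^2\ge1-R^2$. If $x\in B_\rho'$, then \eqref{eq.Tz} gives
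\[
|T_z(x)-x_\circ-\mu x|\le r+C\rho^2.
\]
In particular $T_z(x)\in B_{1/j}(x_\circ)$ when $r$ and $\rho$ are small. If in addition $T_z(x)\in\Lambda(u_g)$, flatness yields
\[
\mu|x\cdot\nu|\le\delta\mu\rho+2(r+C\rho^2).
\]
We can therefore fix $L\ge1$ large and $\rho_\circ\le\frac14$ small so that $|x\cdot\nu|\le\delta_1\rho$ whenever $Lr\le\rho\le\rho_\circ$. The same holds for $u_{\tilde g}$, with another vector $\tilde\nu$.

Now, $\de_yw(x)=0$ unless $T_z(x)\in\Lambda(u_g)\cup\Lambda(u_{\tilde g})$, and $W(\cdot,w)\le0$ in $(0,\frac14]$. Thus Lemma~\ref{lem.flat} applies to $w(\rho\,\cdot)$, and
\[
[w]_{\vartheta\rho}\ge\vartheta^{1+\eps}[w]_\rho\qquad\text{for }Lr\le\rho\le\rho_\circ.
\]
Take $r_\circ<\rho_\circ/L$, and iterate from $\rho_\circ$ down to the radius $\rho_*=\vartheta^k\rho_\circ\in[\vartheta Lr,Lr)$. By Lemma~\ref{lem.cone},
\[
[w]_{\rho_*}\ge(\rho_*/\rho_\circ)^{1+\eps}[w]_{\rho_\circ}\ge c\,r^{1+\eps}\ell.
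\]
Finally, if $r_\circ$ is small, both solutions differ from $\Phi$ by at most $Cr^2$ in $T_z(B_{Lr}^+)$. Hence $[w]_{\rho_*}\le Cr^2$, and $\ell\le Cr^{1-\eps}$.
\end{proof}

\section{Dimension of the set of bad data}\label{sec.dim}

We first approximate all the spaces $V_z$ inside a single space of polynomials.

\begin{lem}\label{lem.approx}
There is $d_\circ=d_\circ(n,R)$ such that, for every $z\in\overline{B_R'}$, there is an $(n+1)$-dimensional subspace $U_z\subset\cP_{d_\circ}$ with
\[
\dist(p,V_z)\le\tfrac12\delta_\circ\|p\|_{L^1(S)}\qquad\text{for all }p\in U_z.
\]
\end{lem}

\begin{proof}
The functions $\psi_i^z:=K_z^{-1}\psi_i$, with $0\le i\le n$ and $z\in\overline{B_R'}$, form a compact subset of $L^1(S)$. The spaces $\cP_d$ increase with $d$. Since $S$ is a graph over $\overline{B_1'}$, their union is dense in $L^1(S)$ by the Weierstrass theorem. Hence, given $s>0$, there is $d_\circ$ such that every $\psi_i^z$ is within distance $s$ of some $p_i^z\in\cP_{d_\circ}$. For $\beta\in\R^{n+1}$ we then have
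\[
\Big\|\sum_i\beta_i(p_i^z-\psi_i^z)\Big\|_{L^1}\le s\sum_i|\beta_i|\le C(n,R)\,s\,\Big\|\sum_i\beta_i\psi_i^z\Big\|_{L^1}.
\]
For $s$ small enough, we can take $U_z={\rm span}\{p_0^z,\dots,p_n^z\}$.
\end{proof}

\begin{prop}\label{prop.dim}
For every $\eps\in(0,1)$ there is a countable family $\mathcal A_\eps$ of closed subsets of $L^1(S)$ that covers $\cB_R$ and has the following property.

Let $d\ge d_\circ$ and $N=\dim\cP_d$. Let $I\subset\R$ be compact, and let $s\mapsto G_s$ be a Lipschitz map from $I$ to $L^1(S)$. Put $k=0$ if $I$ is a single point, and $k=1$ otherwise. Then, for every $A\in\mathcal A_\eps$,
\[
\dim_\cH\big\{(s,p)\in I\times\cP_d:G_s+p\in A\big\}\le N+k-1+\frac{n\eps}{1-\eps}.
\]
\end{prop}

\begin{proof}
Let $\delta$ be as in Proposition~\ref{prop.sep}. For each $j$, consider the set of $g\in\cG$ such that $u_g$ has a $j$-cubic point in $\overline{B_R'}$, and the set of $g\in\cG$ such that $u_g$ has a $(j,\delta)$-flat point in $\overline{B_R'}$. Let $\mathcal A_\eps$ consist of the closures in $L^1(S)$ of all these sets. By Lemma~\ref{lem.types}, it covers $\cB_R$.

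Fix $A\in\mathcal A_\eps$, a Euclidean norm $|\cdot|$ on $\cP_d$, and $L>0$. It is enough to estimate the dimension of
\[
X:=\{(s,p)\in I\times\cP_d:|p|\le L,\ G_s+p\in A\}.
\]
Let $r$ be small and $\varrho:=r^{1-\eps}$. The constants below do not depend on $r$ or $z$. Cover $\overline{B_R'}$ by at most $Cr^{-n}$ balls $B_r(z)$ with $z\in\overline{B_R'}$. Sorting the data according to the ball that contains the cubic (or flat) point, and taking closures, we write $A$ as a union of at most $Cr^{-n}$ sets $A_z$. Inequality \eqref{eq.sep} is preserved by limits in $L^1(S)$, so it holds for any two elements of $A_z$. Let $X_z$ be the part of $X$ where $G_s+p\in A_z$.

Take $(s,p),(\tilde s,\tilde p)\in X_z$. Write $p-\tilde p=p_1+p_2$ with $p_1\in U_z$ and $p_2\in U_z^\perp$, and set $h:=G_s-G_{\tilde s}+p_2$. By \eqref{eq.sep} and Lemma~\ref{lem.approx},
\[
\|p_1\|_{L^1}-\|h\|_{L^1}\le\|p_1+h\|_{L^1}\le\tfrac12\|p_1\|_{L^1}+\delta_\circ^{-1}\|h\|_{L^1}+M\varrho.
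\]
Consequently,
\begin{equation}\label{eq.graph}
|p_1|\le C\big(|s-\tilde s|+|p_2|+\varrho\big).
\end{equation}
The space $U_z^\perp$ has dimension $N-n-1$. Hence the projection of $X_z$ onto $I\times U_z^\perp$ can be covered by $C\varrho^{-(k+N-n-1)}$ sets of diameter $\varrho$. By \eqref{eq.graph}, the part of $X_z$ lying above each of them has diameter at most $C\varrho$. Summing over $z$, we cover $X$ by
\[
Cr^{-n}\varrho^{-(k+N-n-1)}=C\varrho^{-\left(N+k-1+\frac{n\eps}{1-\eps}\right)}
\]
sets of diameter at most $C\varrho$. Since $\varrho$ is arbitrarily small, the result follows.
\end{proof}

\section{Proof of main results}\label{sec.main}

We start with the finite-dimensional statement.

\begin{proof}[Proof of Theorem~\ref{thm.codim}]
Let $g\in\cG$ and $d\ge d_\circ$. We apply Proposition~\ref{prop.dim} with $I=\{0\}$ and $G_0=g$, take the union over $A\in\mathcal A_\eps$, and then let $\eps\downarrow0$. This gives
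\begin{equation}\label{eq.codim}
\dim_\cH\{p\in\cP_d:g+p\in\cB_R\}\le N-1.
\end{equation}
The set in \eqref{eq.codim} is closed, and it contains the set \eqref{eq.badp}.
\end{proof}

For the other two theorems, given $R$ we take $d=d_\circ(n,R)$ and split \eqref{eq.Psi} as $\Psi=\Psi_1+\Psi_2$, where $\Psi_1$ collects the terms with $|\alpha|\le d$. Then $\Psi_1$ and $\Psi_2$ are independent, and the law of $\Psi_1$ is absolutely continuous with respect to the Lebesgue measure of $\cP_d$.

\begin{proof}[Proof of Theorem~\ref{thm.main}]
The set $\cG\setminus\cB_R$ is relatively open in $\cG$. By \eqref{eq.codim}, for every $g\in\cG$ it contains $g+p$ for almost every $p\in\cP_d$, so it is dense. This proves (ii).

Now apply \eqref{eq.codim} to the datum $g+\Psi_2\in\cG$, for each fixed value of $\Psi_2$. By Fubini's theorem, the event $\{g+\Psi\in\cB_R\}$ has probability zero. The same is then true for the $F_\sigma$ set $\cB:=\bigcup_{l\ge2}\cB_{1-1/l}$, which contains every datum whose solution has a degenerate point. This proves (i).

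If $g\in C(S)\setminus\cG$, then $g+\Psi$ never belongs to $\cG$, because $\Psi$ vanishes on the equator. Thus all translates of $\cB$ are null for the law of $\Psi$, which is compactly supported in $C(S)$. Hence $\cB$ is shy, as claimed in Remark~\ref{rem.prev}. It is also meagre in $\cG$, by the first part of the proof. Finally, for $g\in\cG\setminus\cB$ we have $\Gamma(u_g)=\Reg(u_g)$, which is a $C^\infty$ manifold of dimension $n-1$ by \cite{ACS08, KPS15, DS16, JN17, KRS19}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.family}]
Let $s(\lambda):=\int_Sg_\lambda$. By \eqref{eq.mono},
\begin{equation}\label{eq.reparam}
\|g_\lambda-g_\mu\|_{L^1(S)}=|s(\lambda)-s(\mu)|\ge c|\lambda-\mu|.
\end{equation}
Let $I$ be the closure of $s([0,1])$, which is compact. By \eqref{eq.reparam}, there is an isometry $s\mapsto G_s$ from $I$ into $L^1(S)$ such that $G_{s(\lambda)}=g_\lambda$.

Fix $R\in(0,1)$ and $\beta\in(0,1)$, and choose $\eps$ with $\frac{n\eps}{1-\eps}<\beta$. For $A\in\mathcal A_\eps$ and $f\in C(S)$, let
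\[
J_A(f):=\{s\in I:G_s+f\in A\}.
\]
Since $A$ is closed and $I$ is compact, any open set that contains $J_A(f)$ also contains $J_A(\tilde f)$ for $\tilde f$ close to $f$. The Hausdorff content $\cH^\beta_\infty(J_A(f))$ is therefore upper semicontinuous in $f$. In particular, $\{f:\cH^\beta(J_A(f))=0\}$ is a Borel set.

Fix the value of $\Psi_2$, and apply Proposition~\ref{prop.dim} to the map $s\mapsto G_s+\Psi_2$. It shows that the set $X=\{(s,p)\in I\times\cP_d:G_s+\Psi_2+p\in A\}$ satisfies $\cH^{N+\beta}(X)=0$. By the slicing inequality \cite[Theorem 7.7]{Mat95},
\[
\int^*_{\cP_d}\cH^\beta\big(J_A(\Psi_2+p)\big)\,dp\le C\,\cH^{N+\beta}(X)=0.
\]
By Fubini's theorem, with probability one we have $\cH^\beta(J_A(\Psi))=0$ for all the countably many $A\in\mathcal A_\eps$.

If $g_\lambda+\Psi\in\cB_R$, then $s(\lambda)\in J_A(\Psi)$ for some $A\in\mathcal A_\eps$. The inverse of $\lambda\mapsto s(\lambda)$ is Lipschitz by \eqref{eq.reparam}. Hence, with probability one,
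\[
\cH^\beta\big(\{\lambda\in[0,1]:\Deg(u_{g_\lambda+\Psi})\cap\overline{B_R}\ne\varnothing\}\big)=0.
\]
We finish by letting $R\uparrow1$ and $\beta\downarrow0$ along sequences.
\end{proof}

\section{An example of codimension one}\label{sec.example}

A degenerate point appears at the moment when a solution first touches the obstacle. This simple mechanism already shows that Theorem~\ref{thm.codim} is optimal.

\begin{prop}\label{prop.example}
Let $\varphi=-|x'|^2$ and $g=0$. Then, for every $R\in(0,1)$ and $d\ge0$, the set \eqref{eq.badp} has positive $\cH^{N-1}$ measure.
\end{prop}

\begin{proof}
For $p\in\cP_d$, let $h_p$ be the harmonic function in $B_1$ that is even in $y$ and equals $p$ on $S$. Consider the continuous function
\[
F(p):=\min_{\overline{B_1'}}\,(h_p-\varphi).
\]
Suppose that $F(p)=0$ and $\|p\|_{L^\infty(S)}<R^2$. Then $u_p=h_p$, and the contact set is nonempty and contained in $B_R'$. By analyticity it has empty interior, so it coincides with the free boundary. All its points are degenerate, since they are minima of the smooth function $h_p-\varphi$. Thus $p$ belongs to \eqref{eq.badp}.

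Let $s_\circ=R^2/2$. Since $h_y>0$ in $B_1$, we have $F(-s_\circ y)<0<F(s_\circ y)$. By continuity, for every $p$ close enough to $0$ there is $s\in(-s_\circ,s_\circ)$ with $F(p+sy)=0$. The projection of \eqref{eq.badp} onto the $(N-1)$-dimensional space $\cP_d/\R y$ therefore contains a neighbourhood of the origin, and the claim follows.
\end{proof}

\end{document}
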